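\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\Z{\mathbb Z}
\def\C{\mathcal C}
\def\A{\mathcal A}
\def\sT{\mathsf T}
\def\sA{\mathsf A}
\def\sB{\mathsf B}
\def\sC{\mathsf C}
\def\sD{\mathsf D}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title[Translation numbers in the Artin generators]
{Translation numbers in a braid group with respect to\\
the Artin generators are rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, when length is measured in the Artin generators, every braid
has a power that is a product of two commuting conjugates of periodically
geodesic braids, whose translation numbers add. Hence all translation
numbers in the braid group $B_n$ are rational. We also show that they can
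be computed in polynomial space. For every large fixed $n$, comparing a
translation number with a given integer is PSPACE-complete, and the
denominators are unbounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $X$, and write $|g|_X$ for
the least number of letters from $X\cup X^{-1}$ that spell $g$. The limit
$$t_X(g)=\lim_{k\to\infty}\frac{|g^k|_X}{k}$$
is the \emph{translation number} of $g$~\cite{GS91}. The element $g$ is
\emph{periodically geodesic} if $|g^k|_X=|k|\cdot|g|_X$ for every integer
$k$, or equivalently if $|g|_X=t_X(g)$.

Translation numbers can be irrational~\cite{Con97}. In a hyperbolic group,
however, a bounded power of each element is conjugate to a periodically
geodesic element, so they are rational with bounded
denominators~\cite{Gro87,Swe95}. Lee and Lee~\cite{LL07,LL08} obtained the
same conclusions for Garside groups, and in particular for the braid groups
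$B_n$, when $X$ is the set of simple elements. Their proofs depend on the
fact that this length can be read off the normal form.

The usual length of a braid is a different one. From now on $|g|$ and
$t(g)$ refer to the Artin generators $\sigma_1,\ldots,\sigma_{n-1}$. Thus
$|g|$ is the least number of crossings in a diagram of $g$, and $t(g)$ is
its stable crossing number. No normal form is known to display this length.
Paterson and Razborov~\cite{PR91} proved that recognizing shortest words is
co-NP-complete when $n$ is part of the input. For $B_3$,
Berger~\cite{Ber94} found shortest words and Sabalka~\cite{Sab03} showed
that translation numbers are integers. For $n\ge4$ we know of no earlier
proof that $t(g)$ is always rational, or that it is computable.
Our main result is the following.

\medskip\noindent
\textbf{Theorem A} (Theorem~\ref{thm:main}).\ \
Let $g\in B_n$. There are an integer $k\ge1$ and commuting braids $a,b$,
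each conjugate to a periodically geodesic braid, such that
$$g^k=ab\qquad\mbox{and}\qquad t(g^k)=t(a)+t(b).$$
In particular $t(g)$ is rational. For fixed $n$, one can take $\log k$
bounded by a polynomial in $|g|$.

\medskip\noindent
\textbf{Theorem B} (Theorem~\ref{thm:pspace}).\ \
For each fixed $n$, the number $t(g)$ can be computed from a word for
$g\in B_n$ in polynomial space.

\medskip
With simple elements as generators, a bounded exponent and a
polynomial-time algorithm are available~\cite{LL07,LL08}. The next theorem
shows that the much weaker bounds above are of the right kind.

\medskip\noindent
\textbf{Theorem C} (Theorem~\ref{thm:hard}).\ \
There are $n_0$ and $\epsilon>0$ such that the following hold for each
fixed $n\ge n_0$.
\begin{enumerate}
\item[(i)] It is PSPACE-complete to decide, given a word for $g\in B_n$ and
an integer $\theta$, whether $t(g)\le\theta$.
\item[(ii)] For infinitely many $g\in B_n$, the denominator of $t(g)$
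exceeds $2^{|g|^\epsilon}$. For these braids, no power $g^k$ with
$1\le k\le 2^{|g|^\epsilon}$ is conjugate to a periodically geodesic braid.
\end{enumerate}

\medskip
We remark that one part of the comparison with~\cite{LL08} stays open. We
do not know whether a single factor always suffices in Theorem~A when the
exponent is unrestricted. Also, our $n_0$ is very large.

\medskip
Here is an outline of the proofs. After the strands are given weights, the
length of a reducible braid splits exactly into the lengths of its
components. For a pseudo-Anosov braid $g$ the difficulty is the center:
positive words are geodesic, and they can wander arbitrarily far from the
subgroup $\langle g,\Delta^2\rangle$. We show that wandering is never
necessary. Then $t(g)$ is the value of a linear program with two equations,
and these account for the two factors in Theorem~A. This last step is the
familiar description of the stable norm of a periodic graph
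(see~\cite{Fri13}).

For Theorem~C we build a braid whose cheapest powers have to iterate a
given Boolean map. The use of cables as weights, and of extra strands that
detect the order of other strands, comes from~\cite{PR91}. Storing data in
a product of two free groups goes back to Mihailova~\cite{Mih58}; see
also~\cite{LZ15}. The ordering argument in \S\ref{sec:test} is modeled on
the Behrstock inequality~\cite{Beh06,BBF15}.

\section{Braid groups}

We refer to~\cite{BB05,FM12} for background.

\subsection{Diagrams and weights}

A \emph{diagram} is a generic motion of $n$ distinct points, the strands,
in the plane. Two strands \emph{cross} when their $x$-coordinates agree.
We call the $y$-coordinate the \emph{height}. A crossing is positive if the
higher strand passes from left to right. Words are read from left to right.
Let $P_n$ be the pure braid group, $a_{ij}$ its standard generators, and
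$\Delta$ the half twist.

Give the strands positive integer weights $w=(w_1,\ldots,w_n)$, and let a
crossing of strands $i$ and $j$ \emph{cost} $w_iw_j$. Let $|g|_w$ be the
least cost of a diagram of $g$. For pure $g$ put
$t_w(g)=\lim|g^k|_w/k$, and call $g$ periodically geodesic if
$|g|_w=t_w(g)$. When a braid is conjugated, we permute the weights with the
strands. Then $t_w$ is conjugacy invariant, homogeneous, and subadditive on
commuting elements. The signed number of crossings of two given strands is
a braid invariant. Hence a diagram whose crossings all have the same sign
has least cost.

\begin{lemma}\label{lem:tube}
Divide the strands into blocks $I$ of consecutive strands. Suppose that
$g\in P_n$ is obtained from a pure braid $h$ by replacing each strand with
a tube that contains a pure braid $g_I$. Give the strands of $h$ the
weights $\bar w_I=\sum_{i\in I}w_i$. Then
$$|g|_w=|h|_{\bar w}+\sum_I|g_I|_w\qquad\mbox{and}\qquad
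t_w(g)=t_{\bar w}(h)+\sum_I t_w(g_I).$$
\end{lemma}

\begin{proof}
Cabling a cheapest diagram of $h$ and appending cheapest diagrams of the
$g_I$ gives the inequality $\le$. Conversely, take any diagram of $g$. The
strands of $I$ form a diagram of $g_I$. Now select one strand from each
block independently, taking $i\in I$ with probability $w_i/\bar w_I$. The
selected strands form a diagram of $h$. Its expected $\bar w$-cost equals
the $w$-cost of all crossings between different blocks. This proves the
first formula, and applying it to $g^k$ gives the second.
\end{proof}

\subsection{Some results on reduction and curve graphs}

A curve is \emph{round} if it is a circle around a block of consecutive
strands, of size between $2$ and $n-1$. A pure braid that preserves a round
curve has the form in Lemma~\ref{lem:tube}, with this block as the only
nontrivial one. In the next theorem, $\preccurlyeq$ is the prefix order of
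Garside theory. Part (i) is from~\cite{EM94}. Part (ii) combines the
Nielsen--Thurston classification with the theorem of~\cite{BGN95} that a
reducible braid has an element with round reducing curves in its super
summit set.

\begin{theorem}\label{thm:red}
Let $g\in P_n$ be given by a word of length $L$, and let $\Sigma$ be the
set of conjugates $h$ of $g$ with
$\Delta^{-L}\preccurlyeq h\preccurlyeq\Delta^L$.
\begin{enumerate}
\item[(i)] Any two elements of $\Sigma$ are joined, inside $\Sigma$, by a
chain of conjugations by simple elements.
\item[(ii)] Either $g$ is a power of $\Delta^2$, or $g$ is pseudo-Anosov,
or some element of $\Sigma$ preserves a round curve.
\end{enumerate}
\end{theorem}

Note that $g\in\Sigma$, and that elements of $\Sigma$ have length $O(L)$
for fixed $n$.

For $n\ge3$ let $G=B_n/\langle\Delta^2\rangle$, with the word metric $d$
given by the Artin generators. This group has finite index in the mapping
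class group of the sphere with $n+1$ punctures. Let $\C$ be the curve graph
of that surface and $o$ a vertex. For $x,y\in G$ and a subsurface $Y$, let
$d_Y(x,y)$ be the subsurface distance between the corresponding translates
of a fixed marking. We use the following results of Masur and
Minsky~\cite{MM99,MM00}.

\begin{theorem}\label{thm:MM}
There are $c,M>0$, depending only on $n$, such that the following hold.
\begin{enumerate}
\item[(i)] $\C$ is hyperbolic, and $d_\C(o,g^io)\ge c|i|$ for all
pseudo-Anosov $g$ and all $i\in\Z$.
\item[(ii)] If $Y$ is a proper subsurface and $d_Y(x,y)>M$, then every
geodesic $[xo,yo]$ has a vertex disjoint from $Y$.
\item[(iii)] For every large $K$, the distance $d(x,y)$ equals the sum of
those $d_Y(x,y)$ that are at least $K$, up to multiplicative and additive
constants. Here $Y$ ranges over all subsurfaces, including the whole
surface.
\end{enumerate}
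\end{theorem}

\section{Geodesics modulo the center}

In \S\S3--5 the total weight of the strands is fixed, and a
\emph{constant} depends only on it. A quantity is \emph{small} if it is
bounded by a polynomial in $L$ whose degree and coefficients are constants.
In this section $n\ge3$.

\begin{lemma}\label{lem:qg}
There is a constant $C$ such that every braid has a word of least cost of
the form $u\Delta^{2j}$, in which each subword $v$ of $u$ has at most
$C\,d(1,v)$ letters.
\end{lemma}

\begin{proof}
Here $\Delta^{2j}$ is written with letters of one sign. Among the words of
least cost of this form, take one with $u$ shortest. Let $v$ be a subword
of $u$ with $m$ letters, and put $e=d(1,v)$. Write $v=h\Delta^{2i}$, where
$h$ is a word with $e$ letters. Since $v$ has least cost,
$m\le C'(e+|i|)$ for a constant $C'$.

Put $C=2C'+n^2$ and suppose that $m>Ce$. Then $|i|>e$, say $i>e$. The
product of any letter with $\Delta^2$ is a positive word with at most $n^2$
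letters. So $v=h'\Delta^{2(i-e)}$, where $h'$ is a positive word with at
most $n^2e<m$ letters. This expression is positive, so it costs no more
than $v$. Substitute it for $v$ and move the central factor to the end. We
obtain a word of least cost with a shorter $u$, a contradiction.
\end{proof}

The next lemma is the well-known contraction property of pseudo-Anosov
axes~\cite{Beh06}. We give a proof because we need polynomial bounds.

\begin{lemma}\label{lem:contr}
Let $g$ be pseudo-Anosov, given by a word of length $L$. For $x\in G$
choose $\pi(x)\in\Z$ so that $g^{\pi(x)}o$ is a point of the orbit
$\langle g\rangle o$ nearest to $xo$. There is a small integer $P$ such that
$$|\pi(x)-\pi(y)|\ge P\quad\Longrightarrow\quad
d(x,g^{\pi(x)})\le P\,(d(x,y)+1).$$
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:MM}~(i), the map $i\mapsto g^io$ is a quasi-geodesic
with small constants. The bound in the Morse lemma is polynomial in these
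constants~\cite{GS19}. So the standard properties of nearest-point
projection hold with a small error $\rho$. Namely, if $p,q\in\C$ have
nearest orbit points $p',q'$, then:
\begin{itemize}
\item[(a)] $d_\C(p,q)\ge d_\C(p',q')-\rho$, and if $d_\C(p',q')>\rho$ then
$d_\C(p,p')\le d_\C(p,q)+\rho$;
\item[(b)] for each orbit point $q''$, a geodesic $[q,q'']$ lies within
$\rho$ of the union of $[q,q']$ and the part of the orbit between $q'$ and
$q''$.
\end{itemize}
Choose a small integer $P_0$ with $cP_0>2\rho+2$. Put $i=\pi(x)$ and
$l=i+P_0$. By symmetry we may assume $\pi(y)\ge l$.

Each vertex of $[xo,g^io]$ has $g^io$ as a nearest orbit point. By (b),
each vertex of $[yo,g^lo]$ is within $\rho$ of a vertex that has a nearest
orbit point of index at least $l$. By (a), these two geodesics are more
than $2$ apart. So they cannot both have a vertex disjoint from the same
proper subsurface $Y$. If $d_Y(x,g^i)>M$, it follows that
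$d_Y(y,g^l)\le M$, and hence
$$d_Y(x,g^i)\le d_Y(x,y)+d_Y(g^l,g^i)+M.$$
Fix a large constant $K\ge M$. Whenever $d_Y(x,g^i)\ge3K$, one of the first
two terms on the right is at least $d_Y(x,g^i)/3\ge K$. Sum over $Y$, using
Theorem~\ref{thm:MM}~(iii) with thresholds $3K$ and $K$, and using (a) for
the whole surface. We find that $d(x,g^i)$ is at most a constant times
$d(x,y)+LP_0+\rho+1$.
\end{proof}

\begin{proposition}\label{prop:near}
Let $g\in P_n$ be pseudo-Anosov, given by a word of length $L$. There is a
small $R$ such that each power $g^k$ has a word of least cost whose
prefixes $x$ all satisfy $d(x,\langle g\rangle)\le R$.
\end{proposition}

\begin{proof}
Take the word $u\Delta^{2j}$ of Lemma~\ref{lem:qg}, with $C$ an integer.
The part $\Delta^{2j}$ stays within $n^2$ of $g^k$ in $G$, so it suffices
to consider the path $u$. Put $s=2CLP$ and $R_1=P(s+1)+1$.

Consider a maximal subpath on which the distance to $\langle g\rangle$ is
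at least $R_1$. Let it have $m$ letters and endpoints $x,y$. By
Lemma~\ref{lem:contr}, the value of $\pi$ changes by less than $P$ along
any $s$ consecutive letters of it. So $|\pi(x)-\pi(y)|\le P(m/s+1)$.

The point $x$ is at distance $R_1$ from some $g^i$, and $\pi(g^i)=i$.
Applying Lemma~\ref{lem:contr} to $x$ and $g^i$ gives
$$d(x,g^{\pi(x)})\le R_2:=\max\{R_1+LP,\ P(R_1+1)\},$$
and the same holds for $y$. Therefore
$$m/C\le d(x,y)\le 2R_2+LP(m/s+1).$$
By the choice of $s$, we get $m\le2C(2R_2+LP)$, which is small.
\end{proof}

\section{Periodically geodesic elements}\label{sec:pg}

Let $g\in P_n$ be pseudo-Anosov, with $L$ and $R$ as above. Put
$H=\langle g,\Delta^2\rangle\cong\Z^2$. We define a finite directed graph
$\Gamma$ whose vertices are the words with at most $R$ letters. Whenever
$$u\sigma=hu'\qquad\mbox{with $\sigma=\sigma_i^{\pm1}$ and $h\in H$},$$
there is an edge from $u$ to $u'$. Its \emph{label} is $h$, and its
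\emph{cost} is that of the last letter of $u\sigma$. The label of a walk is
the product of the labels of its edges, and its cost is the sum of their
costs.

If $h=g^i\Delta^{2j}$ labels an edge, then $|i|$ is small by
Theorem~\ref{thm:MM}~(i), and then $|j|$ is small by comparing exponent
sums. The logarithm of the number of vertices is also small. Call a closed
walk \emph{short} if its length is at most the number of vertices. The
label and the cost of a short closed walk can be written with a small
number of binary digits.

\begin{proposition}\label{prop:LP}
Write $H$ additively. Then $t_w(g)$ is the minimum of
$\alpha_1c_1+\alpha_2c_2$ over all pairs of short closed walks in $\Gamma$,
with labels $h_1,h_2$ and costs $c_1,c_2$, and all $\alpha_1,\alpha_2\ge0$
with $\alpha_1h_1+\alpha_2h_2=g$. There is a minimizer with rational
$\alpha_i$, in which each $h_i$ with $\alpha_i>0$ is conjugate to a
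periodically geodesic braid and has $t_w(h_i)=c_i$.
\end{proposition}

\begin{proof}
Let $\tau$ be the minimum of $\sum\alpha_ic_i$ subject to
$\sum\alpha_ih_i=g$ and $\alpha_i\ge0$, where $i$ ranges over all short
closed walks.

Take a word for $g^k$ as in Proposition~\ref{prop:near}. Write each prefix
as $hu$, with $h\in H$ and $u$ a vertex, taking $u$ empty at the two ends.
Since $H$ consists of pure braids, we obtain a closed walk with label $g^k$
and cost $|g^k|_w$. It decomposes into simple cycles, which are short. So
the program is feasible and $|g^k|_w\ge k\tau$. Hence $t_w(g)\ge\tau$.

The program has two equations. So it has an optimal solution supported on
at most two walks with linearly independent labels, and this solution is
rational. If the $i$th walk is based at $u_i$, then it spells a word of
cost $c_i$ for $u_i^{-1}h_iu_i$. Thus $t_w(h_i)\le c_i$, and
$$\tau\le t_w(g)\le\alpha_1t_w(h_1)+\alpha_2t_w(h_2)
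\le\alpha_1c_1+\alpha_2c_2=\tau.$$
Equality holds throughout. In particular $u_i^{-1}h_iu_i$ is periodically
geodesic when $\alpha_i>0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $g\in B_n$ be given by a word of length $L$. There are $k\ge1$, with
$\log k$ small, and commuting braids $a,b$, each conjugate to a
periodically geodesic braid, such that $g^k=ab$ and
$t(g^k)=t(a)+t(b)$. In particular $t(g)$ is rational.
\end{theorem}

\begin{proof}
Replacing $g$ by $g^{n!}$, we may assume that $g$ is pure. We prove the
statement for $t_w$ with arbitrary weights, and with $a,b$ pure, by
induction on $n$. We use the three cases of Theorem~\ref{thm:red}~(ii).

A power of $\Delta^2$ is periodically geodesic. This case includes
$n\le2$.

If $g$ is pseudo-Anosov, let $k$ be a common denominator of
$\alpha_1,\alpha_2$ in Proposition~\ref{prop:LP}, and put
$a=h_1^{k\alpha_1}$ and $b=h_2^{k\alpha_2}$. By Cramer's rule $\log k$ is
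small.

Otherwise we may conjugate $g$ so that it has length $O(L)$ and consists of
an outer braid $h$ with one inner braid $g_I$. Both have fewer than $n$
strands and length $O(L)$. By induction, and after passing to a common
exponent, we have decompositions $h^k=a_0b_0$ and $g_I^k=a_1b_1$. Let $a$
have outer braid $a_0$ and inner braid $a_1$, and define $b$ likewise. Then
$a$ and $b$ commute, and $g^k=ab$. The outer and inner braids can be
conjugated independently. So Lemma~\ref{lem:tube} shows that $a$ and $b$
are conjugate to periodically geodesic braids, and that their translation
numbers add.

Finally, $t(a)$ and $t(b)$ are integers, so $kt(g)$ is an integer.
\end{proof}

\section{Computation of $t(\cdot)$}

\begin{theorem}\label{thm:pspace}
For fixed $n$, the translation number of a braid in $B_n$ can be computed
in polynomial space.
\end{theorem}

\begin{proof}
As before we treat weighted pure braids, by recursion on $n$. We use the
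polynomial-time solution of the word problem~\cite{EM94}, and Savitch's
theorem that nondeterminism can be removed in polynomial space.

If $g$ is a power of $\Delta^2$, then $t_w(g)$ is the absolute value of its
signed cost. If not, we search $\Sigma$ for a braid that preserves a round
curve, that is, commutes with the full twist on some block. By
Theorem~\ref{thm:red}~(i), a nondeterministic machine can reach every
element of $\Sigma$ while storing one word of length $O(L)$ and the
permuted weights. If such a braid is found, we obtain its outer and inner
braids by deleting strands, and apply Lemma~\ref{lem:tube}.

Otherwise $g$ is pseudo-Anosov. We can decide in polynomial space whether a
given label and cost belong to a short closed walk of $\Gamma$, by guessing
the walk one edge at a time. We run through all pairs of such data and take
the minimum in Proposition~\ref{prop:LP}.
\end{proof}

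\section{A strand that tests adjacency}\label{sec:test}

The rest of the paper proves Theorem~C. This section gives the tool that
controls arbitrary diagrams of the braids we shall construct.

Consider a braid with a distinguished strand $z$, which starts and ends at
a base point far to the left. The other $\nu\ge2$ strands are
\emph{ordinary}. A \emph{coil} around an ordinary strand consists of
$\kappa=4\nu+7$ clockwise turns of $z$ on a small circle about it.

During a \emph{lap} the ordinary strands rest. The strand $z$ leaves the
base point and makes a coil around the leftmost ordinary strand. It then
travels to the far right above all strands, and returns below all strands.
On the way it \emph{tests} one or more pairs $(p,q)$, each once, where $p$
is the left neighbor of $q$ in the $x$-order. To test a pair, $z$ leaves
its route along a vertical line, from above or from below, and goes to the
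midpoint of the segment $pq$. Moving along the segment, it makes coils
around $q$, $p$ and $q$ in turn. Then it goes back along the vertical line.

A \emph{model} is a diagram in which $z$ moves only in laps, and the
leftmost ordinary strand is always the same. In a model all crossings of
$z$ are positive, and consecutive coils surround different strands. There
are at most $2\nu$ crossings of $z$ between consecutive coils, before the
first coil, or after the last.

Let $S$ be the plane minus the initial positions of the ordinary strands.
In any diagram, extend the motion of the ordinary strands to an ambient
isotopy, compactly supported to the right of the base point. Use it to
\emph{pull back} figures to $S$. The path of $z$ pulls back to a loop whose
homotopy class depends only on the braid.

\begin{lemma}\label{lem:test}
Let a model and a diagram $D$ represent the same braid. The time of $D$ can
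be divided into consecutive intervals, one for each lap of the model and in
the same order, with the following property.

Let $\A$ be a set of ordinary strands. Suppose that in the interval of a
lap, no strand of $\A$ crosses another ordinary strand, and all crossings
of $z$ are positive. Let the lap test $p,q\in\A$. Then in this interval $p$
and $q$ are neighbors among the strands of $\A$. Moreover, after pulling
back to $S$, the segment $pq$ of the model is homotopic to an arc of $D$
from $p$ to $q$ in the vertical strip between them.
\end{lemma}

\begin{proof}
Give $S$ a complete hyperbolic metric of finite area. Let $\xi$ be a
parabolic point over one of the strands. Choose the upper half-plane model
in which $\xi=\infty$ and the stabilizer of $\xi$ is generated by
translation by $1$. For boundary points $\eta,\eta'\ne\xi$ put
$d_\xi(\eta,\eta')=|\eta-\eta'|$. We use two facts.
\begin{itemize}
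\item[(a)] If $\eta,\eta'$ are the ends of a lift of a simple arc between
cusps, then $d_\xi(\eta,\eta')\le1$. Otherwise the lift would cross its
translate.
\item[(b)] For distinct such points $\xi,\xi'$, and $\eta\ne\xi,\xi'$, we
have $d_\xi(\xi',\eta)\,d_{\xi'}(\xi,\eta)\le1$. Indeed, put $\xi'=0$. Its
stabilizer is generated by $\zeta\mapsto\zeta/(\gamma\zeta+1)$, and
$|\gamma|\ge1$ by Shimizu's lemma~\cite{Shi63}. The product is
$1/|\gamma|$.
\end{itemize}

Lift the pulled-back path of $z$ to the universal cover. At time
$\tau\in[0,1]$, pull back and lift the upward vertical ray from $z$, and
let $\omega(\tau)$ be its endpoint. This point changes only when $z$ passes
below a strand. By (a), it then moves by at most $1$ in each $d_\xi$. The
points $\omega(0)$ and $\omega(1)$ are the same for $D$ and for the model.

Let $\xi_1,\ldots,\xi_m$ be the parabolic points encircled by the lifted
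coils of the model. Put $\xi_0=\omega(0)$, $\xi_{m+1}=\omega(1)$ and
$d_k=d_{\xi_k}$. In the model, the $k$th coil moves $\omega$ by $\kappa$ in
$d_k$. During that coil, $\omega$ is joined to $\xi_k$ by a lift of a
simple arc. So (a) gives
$$d_k(\xi_{k-1},\xi_{k+1})\ge\kappa-2(2\nu+1)=5 .$$

Now let $\omega$ refer to $D$, and put
$f_k(\tau)=d_k(\xi_{k-1},\omega(\tau))$. By (b), for $1\le k<m$,
$$f_{k+1}>1\quad\Longrightarrow\quad d_k(\xi_{k+1},\omega)<1
\quad\Longrightarrow\quad f_k>4 .$$
Since $f_1(0)=0$, we get $f_k(0)\le1$ for all $k$. Since $f_m(1)\ge5$, we
get $f_k(1)>4$ for all $k$. Let $\tau_k$ be a time just after $f_k$ first
exceeds $1$, and put $\tau_{m+1}=1$. Then $f_k(\tau_k)\le2$ and
$f_k(\tau_{k+1})>4$. Hence $\tau_1<\tau_2<\cdots<\tau_{m+1}$, and
\begin{equation}\label{eq:move}
d_k(\omega(\tau_k),\omega(\tau_{k+1}))>2 .
\end{equation}
The interval of a lap is the union of the intervals $[\tau_k,\tau_{k+1}]$
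over its coils. We add $[0,\tau_1]$ to the first one.

Consider an interval that satisfies the hypothesis. The upward and downward
vertical rays from the strands of $\A$ meet no other ordinary strand, so
their pull-backs move by an isotopy of $S$. Their lifts are dual to a tree,
in which $z$ traces an edge path. Each edge is a positive crossing in one
direction and a negative crossing in the other. So the path does not
backtrack, and it is a geodesic.

The lifts that end at a parabolic point $\xi$ over a strand of $\A$ are
dual to a line $\Lambda_\xi$ in the tree. While $z$ uses no edge of
$\Lambda_\xi$, its lifted ray stays between two consecutive such lifts, so
$\omega$ stays in an interval of $d_\xi$-length at most $1$. By
\eqref{eq:move}, the path of $z$ therefore meets the line of each coil made
around a strand of $\A$.

The three coils of the test correspond to points $\xi,\xi',h\xi$. Here
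$h\ne1$ fixes $\xi'$, and the segment of the model lifts to an arc from
$\xi$ to $\xi'$. Suppose that $\Lambda_\xi$ and $\Lambda_{\xi'}$ are
disjoint, and let $\lambda$ be the bridge from the first to the second.
Since $h$ translates $\Lambda_{\xi'}$, any geodesic from $\Lambda_\xi$ to
$\Lambda_{h\xi}$ runs through $\lambda$, and then backwards through
$h\lambda$. One of these contains a negative crossing, a contradiction.

So the two lines share a vertex. This vertex is a lift of a vertical strip
between neighbors in $\A$, and it has both $\xi$ and $\xi'$ on its
boundary. The lemma follows.
\end{proof}

\section{Braids that iterate a Boolean map}

A \emph{gate} is a partial map of $\{0,1\}^N$ that acts on two adjacent
coordinates by a partial map with nonempty domain, and fixes the other
coordinates. A \emph{program} is a sequence of gates; we write $\Phi$ for
its composition. Swapping, copying, NAND, and the identity restricted to
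inputs with a given bit equal to $0$ are all gates. So any Boolean circuit
that may reject its input can be turned into a program of polynomial size,
with scratch coordinates that are overwritten before they are used.

\begin{proposition}\label{prop:red}
There are constants $n_0,C$ and a polynomial-time algorithm that turns a
program on $N$ bits into a word for a braid $\hat g\in B_{n_0}$ and an
integer $\theta$, such that:
\begin{enumerate}
\item[(i)] if $k\ge1$ and $\Phi^k(s)$ is defined for some $s$, then
$t(\hat g)\le\theta+CN/k$;
\item[(ii)] if $\Phi$ has no periodic point, then $t(\hat g)>\theta$.
\end{enumerate}
\end{proposition}

In this section we construct $\hat g$ and prove (i).

\subsection{Blocks and passes}

Consider twelve points, called \emph{carriers}. They are not strands of our
braid. Six strands, the \emph{runners}, ride on them. Four runners occupy
the carriers $1,2,11,12$. One occupies a carrier in the group
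$\{3,\ldots,6\}$, and one a carrier in the group $\{7,\ldots,10\}$.

The carriers will move by the braids
$\beta_j=\sigma_j\sigma_{j+1}\cdots\sigma_{11}$ with $j=1,2$. We have
$$\beta_1^{12}=\Delta^2,\qquad \beta_2\beta_1^{-1}=\sigma_1^{-1},\qquad
\beta_1\sigma_i\beta_1^{-1}=\sigma_{i+1}\quad(i\le10).$$
So, modulo the center, the monoid generated by $\beta_1,\beta_2$ contains
every $\sigma_i^{-1}$. It also contains every $\sigma_i$, because
$\Delta^{-2}$ has a negative word that begins with $\sigma_i^{-1}$. Thus
for each word $W$ in $B_{12}$ we can write some $W\Delta^{2e}$ as a
nonempty positive word in $\beta_1,\beta_2$, of linear length.

In the pure braid group $P_6$ of the runners, the subgroups
$F=\langle a_{13},a_{23}\rangle$ and $F'=\langle a_{45},a_{46}\rangle$ are
free and commute with each other. Given four \emph{alternatives}
$(u_\varepsilon,v_\varepsilon)\in F\times F'$, $0\le\varepsilon\le3$, all
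of exponent sum zero, put
$$W=\prod_\varepsilon
u_\varepsilon(a_{1,3+\varepsilon},a_{2,3+\varepsilon})\,
v_\varepsilon(a_{7+\varepsilon,11},a_{7+\varepsilon,12})
\cdot\prod_{\varepsilon\ne\eta}a_{3+\varepsilon,7+\eta}\ \in P_{12}.$$
A positive word in $\beta_1,\beta_2$ for $W\Delta^{2e}$ is a \emph{block}
with these alternatives. If fewer than four alternatives are wanted, we
repeat one. Suppose that the two movable runners ride on the carriers
$3+\varepsilon$ and $7+\eta$. If $\varepsilon=\eta$, then the runners form
the braid $u_\varepsilon v_\varepsilon\Delta^{2e}$, with $30e$ crossings.
If $\varepsilon\ne\eta$, they have $30e+2$ crossings. The word
$\beta_1^{12}$ is the \emph{empty block}. In it the runners form
$\Delta^2$, whatever $\varepsilon$ and $\eta$ are.

A \emph{routing} of a sequence of blocks is a choice of
$(\varepsilon,\eta)$ for each block. It is \emph{coherent} if
$\varepsilon=\eta$ in every nonempty block. The coherent routings are
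exactly those with the fewest crossings.

The elements $c_0=a_{13}a_{23}^{-1}$ and $c_1=a_{13}^{-1}a_{23}$ freely
generate a subgroup of $F$. Define $c'_0,c'_1\in F'$ in the same way. For
$s\in\{0,1\}^N$ put
$$c(s)=c_{s_1}\cdots c_{s_N},\qquad c'(s)=c'_{s_N}\cdots c'_{s_1}.$$
For each gate $f$ we form two \emph{passes}. Each begins with the empty
block.
\begin{itemize}
\item The \emph{forward pass} goes through the coordinates from $N$ down to
$1$. For a coordinate on which $f$ does not act, it has a block with
alternatives $(c_x^{-1},c'_x)$, $x\in\{0,1\}$. For the two remaining
coordinates it has one block, with an alternative
$((c_xc_y)^{-1},c'_{y'}c'_{x'})$ for each instance $(x,y)\mapsto(x',y')$ of
the gate.
\item The \emph{backward pass} has $N$ blocks with alternatives
$(c_x,(c'_x)^{-1})$, $x\in\{0,1\}$.
\end{itemize}
Let $e$ be the sum of the exponents of $\Delta^2$ in the blocks of a pass.
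The coherent routings of a forward pass give exactly the braids
$c(s)^{-1}c'(f(s))\Delta^{2e}$, with $s$ in the domain of $f$. Those of a
backward pass give exactly the braids $c(s)c'(s)^{-1}\Delta^{2e}$.

A \emph{period} consists of the forward and backward passes of all the
gates, in order. Let $\ell$ be the number of crossings between runners in a
coherent routing of a period.

\subsection{Posts and doors}

Besides $z$ and the runners, our braid has \emph{posts} and \emph{doors}.
Together these form the \emph{background}.

Posts never change their $x$-coordinates. A \emph{slot} is a pair of
consecutive posts. From left to right, the posts form
$$\mbox{left depot},\ \ X,\ V_1,\ V_2,\ \ \mbox{stations }1,\ldots,13,\ \
V_2',\ V_1',\ Y,\ \ \mbox{right depot}.$$
Each depot consists of $48$ slots. Station $i$ consists of the slots
$\sA_i,\sB_i,\sC_i,\sD_i$, preceded by a slot $\sT_i$ when $i\le3$. The
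\emph{rest point} $s_i$ lies on the $x$-axis between $\sB_i$ and $\sC_i$.
The posts of the $\sT_i$ have height $3$. The four posts $V_i,V_i'$ have
height $1$ unless stated otherwise, and all other posts have height $-1$.
The \emph{left bay} is the strip between $X$ and $V_1$, and the
\emph{right bay} is the strip between $V_1'$ and $Y$.

There are $48$ doors, in two \emph{teams} $l_i,r_i$ and $l_i',r_i'$, where
$1\le i\le12$. Each door has its own slot in each depot. The \emph{home} of
an $l$-door is the right depot, and that of an $r$-door is the left depot.
Doors move horizontally, at distinct heights below $-1$, with one exception
stated below. Doors sent to slots at the same time move at nearly constant
speeds, so that any two cross at most once. A \emph{convoy} is a set of
carriers and doors that move without changing their order, and that pass a
pair of posts $V_1,V_2$ or $V_1',V_2'$ one at a time.

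\subsection{Rounds}

Each letter $\beta_j$ of a block is carried out by a \emph{round}. The last
round of a block is a \emph{mixing} round. In a mixing round, the doors
$r_i'$ and $l_{i+1}'$ with $i\in\{3,4,5,7,8,9\}$ are called \emph{inner}.

At the start of a round, carrier $i$ is at $s_i$, the doors $l_i',r_i'$ are
in $\sB_i,\sC_i$, and the first team is at home. The door $l_j$ travels at
height $4$ in this round. There are twelve steps. Each ends with a
\emph{checkpoint}, and some contain extra checkpoints.

\begin{enumerate}
\item The door $l_j$ goes to $\sT_j$, and every other $l_i$ goes to
$\sA_i$. For $i<j$ the door $r_i$ goes to $\sD_i$. The door $r_j$ goes to
$\sC_{13}$.
\item The doors of the second team go to the depots opposite their homes.
\item They return home.
\item The carriers $1,\ldots,j$, with the doors $l_1,\ldots,l_j$ and
$r_1,\ldots,r_{j-1}$, move in convoy into the left bay. There is an extra
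checkpoint for $l_j$, just after it passes $V_1$.
\item Carrier $j$ rises to height $2$ and travels to the point above
$s_{13}$. The door $l_j$ follows it as far as $\sT_{j+1}$.
\item The door $l_j$ goes to the left depot. For $j<i<12$ the door $r_i$
goes to $\sD_i$, and $r_{12}$ goes to $\sB_{13}$.
\item The carriers $i>j$, with their doors $l_i,r_i$, move in convoy into
the left bay. They stop to the left of the point where carrier $j$ rose.
The posts $V_1,V_2$ sink to height $-1$, and carrier $j$ sinks to
$s_{13}$. The eleven carriers in the bay and their doors then return in
convoy. There is an extra checkpoint for each door, just before it passes
$V_1$. These carriers stop at $s_2,\ldots,s_{12}$, each with its doors in
the slots $\sB,\sC$ of its station. The posts $V_1,V_2$ rise again. We now
renumber the carriers from left to right.
\item The doors $l_i',r_i'$ go to $\sA_{i+1},\sD_{i+1}$, except that inner
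doors stay at home.
\item The doors of the first team go to the depots opposite their homes.
\item They return home.
\item All carriers, with the doors placed in step 8, move in convoy into
the right bay, and $V_1',V_2'$ sink to height $-1$. In a mixing round, each
movable runner may now move along the axis to another carrier of its group.
The convoy returns, with an extra checkpoint for each door just before it
passes $V_1'$. It stops with carrier $i$ at $s_i$ and its doors in
$\sB_i,\sC_i$, and $V_1',V_2'$ rise again. Finally, each inner $r_i'$ goes
to $\sB_{i+1}$, and each inner $l_{i+1}'$ goes to $\sC_i$.
\item Each such pair of inner doors exchanges slots.
\end{enumerate}

The carriers have now formed the braid $\beta_j$, and the starting position
is restored.

Throughout the round, the carriers lie in a thin disk $\Omega$ that moves
by an isotopy and misses the background. It is a neighborhood of the
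segment of the axis spanned by the carriers, except in steps 5--7. There it
is a neighborhood of the union of two arcs: the trace of carrier $j$ since
it began to rise, and the segment spanned by the foot of that trace and the
other carriers. In step 7 this tree becomes an arc, which is lowered to the
axis after $V_1,V_2$ have sunk.

At a checkpoint, call two background strands \emph{accessible} if no
background strand or carrier lies between them in the $x$-order, and the
segment joining them misses $\Omega$, as does one of the two vertical rays
from its midpoint. At each checkpoint $z$ makes $K$ laps, which avoid
$\Omega$ and test all accessible pairs. The constant $K$ is chosen below.

Say that a checkpoint \emph{locates} a door if the door is in a slot, or if
it is the extra checkpoint for that door. The following properties are read
off from the twelve steps. They hold for every routing, also across the
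boundary between two rounds.
\begin{itemize}
\item[(R1)] A door in a slot forms an accessible pair with each post of the
slot. At the extra checkpoint for a door, $(\mbox{door},V_1)$ and
$(V_1,V_2)$ are accessible, or the same holds with $V_1',V_2'$.
\item[(R2)] For any two consecutive posts there is a checkpoint in each
round at which they are accessible, or form a slot containing a door. For
the posts up to $V_1'$, take the first checkpoint of step 11. For the
others, take the end of step 1.
\item[(R3)] Between consecutive checkpoints that locate a door, it crosses
each post at most once.
\item[(R4)] Between consecutive checkpoints at which all doors are in
slots, two doors cross at most once. (In steps 4--7, doors cross each other
only in step 6.)
\item[(R5)] Between consecutive checkpoints at which a given door is in a
depot, it crosses each runner once if the two depots differ, and not at all
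otherwise.
\item[(R6)] A runner goes from one bay to the other by crossing each
intermediate post once. The pair $(X,V_1)$ is accessible at the ends of
steps 1 and 7, and between these times each runner goes once around $V_1$.
The same holds for $(V_1',Y)$ and $V_1'$ at the ends of steps 8 and 11.
\end{itemize}

\subsection{The braid}

Let $Q$ be a constant that bounds the number of crossings between ordinary
strands in a round, and put $U=6Q$. Give the weight $1$ to $z$ and the
doors, the weight $U$ to the runners, the weight $U^3$ to $X$ and $Y$, and
the weight $U^2$ to the other posts. In a round, a crossing between
ordinary strands then costs at most $U^3$. A crossing of two posts, or of a
runner with $X$ or $Y$, would cost at least $U^4$. Put $K=U^4$.

Between passes we place the runners at $s_1,s_2,s_3,s_7,s_{11},s_{12}$. For
$\phi\in P_6$, let $\iota(\phi)$ be the braid in which the runners form
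$\phi$ inside the resting disk $\Omega$ and nothing else moves.

Now fix the motion of the background and of $z$ through the rounds of a
pass, and let the runners move inside $\Omega$. At each time, the inclusion
of the configuration space of $\Omega$ into that of the plane is a homotopy
equivalence. So the total braid depends only on the braid $\phi\in P_6$
formed by the runners. It therefore equals $O\iota(\phi)=\iota(\phi)O$,
where $O$ is the total braid for $\phi=1$.

Before each pass we insert a \emph{pin} $Z$, which consists of
$\ell+3Q+1$ laps.
\begin{itemize}
\item Before a backward pass, the laps test all pairs of neighboring
ordinary strands to the left of station 7. These include the first three
runners. The laps avoid a disk around the segment $[s_7,s_{12}]$, so $Z$
commutes with $\iota(F')$.
\item Before a forward pass, they test all such pairs to the right of
station 6. These include the last three runners. The laps avoid a disk
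around $[s_1,s_3]$, so $Z$ commutes with $\iota(F)$.
\end{itemize}
Define the weighted pure braid
$$g=\prod_{\mbox{\scriptsize passes of a period}} Z\,O\,\iota(\Delta^{2e}).$$
As a model for $g$ we take the routing with $\varepsilon=\eta=0$
throughout, followed at the end of each pass by a correcting motion of the
runners inside $\Omega$.

Let $\theta$ be the cost of a period, pins included, under a coherent
routing and without corrections. It does not depend on the coherent
routing, by (R5) and (R6), and because a lap passes each runner twice
wherever it is.

Finally, let $\hat g$ be obtained from $g$ by replacing each strand of
weight $w_i$ with $w_i$ parallel strands. The number $n_0$ of strands of
$\hat g$ is a constant, and $\hat g$ and $\theta$ can be computed in
polynomial time. By Lemma~\ref{lem:tube}, $t(\hat g)=t_w(g)$.

\begin{proof}[Proof of Proposition~\ref{prop:red}~(i)]
Route $k$ periods coherently, following the computation of $\Phi^k(s)$.
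This gives a braid $g'$ of cost $k\theta$. For a forward pass with gate $f$
and input $x$, the commutation relations above give
$$\iota(c(x))\cdot ZO\,\iota\big(c(x)^{-1}c'(f(x))\Delta^{2e}\big)
=ZO\,\iota(\Delta^{2e})\cdot\iota(c'(f(x))).$$
In the same way, a backward pass turns $\iota(c'(x))$ on the left into
$\iota(c(x))$ on the right. Hence
$\iota(c(s))\,g'=g^k\,\iota(c(\Phi^k(s)))$. It follows that
$k\,t_w(g)\le|g^k|_w\le k\theta+CN$ for a constant $C$.
\end{proof}

\section{Hardness of computing $t(\cdot)$}

We now prove Proposition~\ref{prop:red}~(ii). Assume that
$t_w(g)\le\theta$. For each $k$ choose a diagram $D$ of $g^k$ of cost at
most $k\theta+o(k)$, where $o(k)$ refers to $k\to\infty$ with the program
fixed. We shall show that $\Phi$ has arbitrarily long orbits, and hence a
periodic point.

\subsection{Good rounds}

Apply Lemma~\ref{lem:test} to $D$ and to $k$ copies of the model. The
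\emph{interval of a round} is the union of the intervals of its laps. The
laps of a pin are counted with the round that follows it.

Call a lap of a checkpoint \emph{clean} if, in its interval, no background
strand crosses an ordinary strand and $z$ has no negative crossing. Call a
round \emph{good} if each of its checkpoints has a clean lap and, in its
interval, no two posts cross and no runner crosses $X$ or $Y$. The other
rounds are \emph{bad}. For each checkpoint of a good round, choose a time
in a clean lap. We refer to these times by the names of the checkpoints.

\begin{lemma}\label{lem:good}
In a run of consecutive good rounds the following hold, after rotating the
plane by $\pi$ if necessary.
\begin{enumerate}
\item[(i)] The posts are in the same order as in the model.
\item[(ii)] A door located by a checkpoint is, at that time, between the
same two consecutive posts as in the model.
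\item[(iii)] In each round, each runner visits the left bay between the
ends of steps 1 and 7, and the right bay between the ends of steps 8 and
11. In particular, it is always between $X$ and $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:test} with $\A$ the background. By (R1) and (R2),
posts that are consecutive in the model are consecutive in $D$. Since posts
do not cross, their order is that of the model or its reverse. This gives
(i), and then (R1) gives (ii).

For (iii), suppose that a runner avoids the left bay from the end of step 1
to the end of step 7. Fill in all punctures of $S$ except this runner, $X$
and $V_1$. The strip between $X$ and $V_1$ then contains no puncture during
that time. By Lemma~\ref{lem:test}, the segments $XV_1$ of the model at the
two checkpoints pull back to homotopic arcs. But in the model these three
strands form $\sigma_2^2$ between the two checkpoints, and $\sigma_2^2$
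does not preserve the segment joining the first two strands. The right bay
is treated in the same way.
\end{proof}

For each pair of ordinary strands, other than two posts or two runners, we
single out some times in the good rounds, called \emph{witnesses}:
\begin{itemize}
\item for a door and a post, the checkpoints that locate the door;
\item for two doors, the checkpoints at which all doors are in slots;
\item for a door and a runner, the checkpoints at which the door is in a
depot;
\item for a runner and a post, one visit to each bay per round, as in
Lemma~\ref{lem:good}~(iii).
\end{itemize}
Every such pair has a witness in every good round. At a witness, the two
strands are in the same order as at the corresponding time of any routing.
By (R3)--(R6), a routing crosses them at most once between consecutive
witnesses. So, within a run of good rounds, $D$ crosses them at least as
often as a routing does between consecutive witnesses.

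A \emph{fault} is any one of the following:
\begin{itemize}
\item a bad round;
\item a pair of strands, with two consecutive witnesses in a run of good
rounds, between which the pair crosses more often than in a routing;
\item a negative crossing of $z$ in a good round;
\item a negative crossing of two runners.
\end{itemize}

\begin{lemma}\label{lem:fault}
The diagram $D$ has $o(k)$ faults, and it has $k\ell+o(k)$ crossings
between runners.
\end{lemma}

\begin{proof}
We compare $D$ with $k$ coherently routed periods, whose cost is $k\theta$.
In those periods, the crossings that involve $z$ and the crossings between
runners are all positive. Their signed costs are the same as in $g^k$. So
for crossings of these two kinds, the cost in $D$ exceeds the cost in the
routing by twice the cost of the negative ones.

Let $E$ be the cost in $D$ of all the remaining crossings, plus twice the
cost of the negative crossings of $z$. Let $kE_0$ be its value in the
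routing, and let $b$ be the number of bad rounds.

A bad round contributes at least $U^4$ to $E$. Indeed, it contains either a
crossing of cost at least $U^4$, or $K$ laps that are not clean. In the
routing the same round contributes at most $QU^3$.

In a maximal run of good rounds, the witnesses account for all crossings of
the routing except some in the first and last rounds of the run. These
cost at most $2QU^3$. There are at most $b+1$ such runs. If $b'$ is the
number of faults of the second and third kinds, then
$$E\ge kE_0+b(U^4-QU^3)-2(b+1)QU^3+b'\ge kE_0-2QU^3+b+b'.$$
So the cost of $D$ is at least $k\theta-2QU^3$ plus the number of faults.
This proves the first claim. The second follows, since the signed number of
crossings between runners is $k\ell$.
\end{proof}

\subsection{Perfect rounds}

Call a round \emph{perfect} if it is neither the first nor the last, and no
fault meets its interval or the intervals of its two neighbors. By
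Lemma~\ref{lem:fault}, all but $o(k)$ rounds are perfect.

In a perfect round, each pair that has witnesses crosses between
consecutive witnesses exactly as often as in a routing. In particular, the
interval of the round contains at most $3Q$ crossings between a background
strand and an ordinary strand. We also have two monotonicity properties.
\begin{itemize}
\item[(M1)] On the trip of a door from its home to the opposite depot, each
runner crosses it exactly once. So, on this trip, a runner to the right of
an $l$-door stays to its right, and a runner to the left of an $r$-door
stays to its left.
\item[(M2)] From a right visit to the next left visit, a runner crosses
posts only leftwards. From a left visit to the next right visit, it crosses
them only rightwards.
\end{itemize}

The \emph{mark} of a good round is the end of its step 12. Say that a
runner is \emph{in cell $i$} if it is to the right of $l_i'$ and to the left
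of $r_i'$. At a mark, the cells are disjoint and in their natural order.

\begin{lemma}\label{lem:trap}
Consider a perfect round for the letter $\beta_j$. Suppose that a runner is
in cell $i$ at some time between the previous mark and the end of step 1.
Let $i^*$ be the position to which $\beta_j$ takes carrier $i$. Then at the
mark of the round the runner is in cell $i^*$. In a mixing round it may
instead be in another cell of the same group.
\end{lemma}

\begin{proof}
By (M1), the runner is still in cell $i$ at the end of step 1, when
$l_i',r_i'$ are in $\sB_i,\sC_i$. So it is to the right of $l_i$, and to
the left of the slot $\sD_i$. We first show that it lies between
$\sA_{i^*+1}$ and $\sD_{i^*+1}$ at the end of step 8.

Suppose $i<j$. The runner is between $l_i$ and $r_i$ at the end of step 1,
and by (M1) it stays between them. At the end of step 8 these doors are in
$\sB_{i^*+1}$ and $\sC_{i^*+1}$.

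Suppose $i>j$. The door $l_i$ crosses no post from the end of step 1 to the
end of step 6, and the runner stays to its right. So the left visit comes
after the end of step 6. By (M2), the runner is still to the left of
$\sD_i$ at that time, hence to the left of $r_i$. From then on it stays
between $l_i$ and $r_i$, as in the first case.

Suppose $i=j$. At the end of step 5 the runner is to the right of $l_j$,
which is in $\sT_{j+1}$. So it has crossed $\sD_j$ rightwards, and its left
visit is over. By (M2), it crosses posts only rightwards from then until
the end of step 8. In particular, it is to the right of $r_{12}$ at the
extra checkpoint for $r_{12}$, when that door is in the left bay. By (M1),
it was already to the right of $r_{12}$ at the end of step 6, when $r_{12}$
was in $\sB_{13}$. So it is to the right of $\sA_{13}$ at the end of step
8. It also stays to the left of $r_j$, which is in $\sC_{13}$. Since
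$i^*=12$, this proves the claim.

If neither $l'_{i^*}$ nor $r'_{i^*}$ is an inner door, (M1) now keeps the
runner in cell $i^*$ until the mark. Otherwise, (M1) keeps it between the
first $l$-door and the last $r$-door of its group. Let $m$ be the least
index in the group such that the runner is to the left of $r_m'$ at the
mark. If $m$ is the first index of the group, the runner is in cell $m$.
If not, (M1) shows that the runner was to the right of $r'_{m-1}$ at the
end of step 11. At that time $l_m'$ was to the left of $r'_{m-1}$. So the
runner was to the right of $l_m'$, and it stays there. Again it is in cell
$m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:red}~(ii)]
Call a period \emph{perfect} if all its rounds are. Its \emph{span} runs
from the last mark of the preceding period to its own last mark. Let its
\emph{count} be the number of crossings between runners in its span.

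In a perfect period, call a pin \emph{clean} if one of its laps has no
crossing between ordinary strands in its interval. If a pin is not clean,
its intervals contain at least $\ell+3Q+1$ such crossings, so the count of
the period exceeds $\ell$.

At a clean pin, apply Lemma~\ref{lem:test} with $\A$ the set of all
ordinary strands. The tested strands form a chain of neighbors, as in the
model. So the three tested runners are in the same cells as in the model.
By Lemma~\ref{lem:trap}, they follow their carriers from then on, for as
long as the rounds are perfect. They change carriers only within their
groups, and only in mixing rounds.

Consider a maximal run of perfect periods. The periods that precede the
first one whose pins are all clean have count greater than $\ell$. In the
periods that follow it, the cells of the six runners at the marks are those
of a routing. In each round of a routing, two runners cross at most once.
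So $D$ needs at least as many crossings to produce the same permutations,
and these periods have count at least $\ell$.

There are $o(k)$ maximal runs, so all but $o(k)$ periods are of one of
these two kinds. The counts sum to at most $k\ell+o(k)$ by
Lemma~\ref{lem:fault}. Hence all but $o(k)$ periods are perfect, follow a
routing, and have count exactly $\ell$. As $k\to\infty$, we obtain
arbitrarily long runs of such periods.

In such a run all pins are clean and the routing is coherent. In each
round, the runners form a positive word in which any two of them cross at
most once. Such a braid is determined by its permutation. So between
consecutive marks, the runners form the same braid as in the routing. The
three runners tested by a pin have the same order at the pin as at the
preceding mark, so they do not cross each other between these two times.

Now take two consecutive pins that test the same strands, and delete all
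untested strands. At each of these pins, by Lemma~\ref{lem:test}, the
segments between neighbors in $D$ and in the model pull back to homotopic
arcs. A braid that preserves the chain of these segments conjugates each
$\sigma_i$ to itself, or acts on the $\sigma_i$ as $\Delta$ does. So it is
a power of $\Delta$. Thus, between the two pins, the braid in $D$ is
$\Delta^{-m}h\Delta^{m'}$, where $h$ is the braid in the model. Two tested
posts cross in neither diagram, so $m=m'$. With the rotation chosen in
Lemma~\ref{lem:good}, the two braids are therefore equal.

Restrict this equality to the three tested runners. In the model they form
a power of their full twist. Suppose that the two passes between the pins
are a backward pass and a forward pass, routed with strings $s$ and $s'$.
The first three runners then form $c(s)c(s')^{-1}$ times the same power of
the full twist, so $s=s'$. Suppose instead that they are a forward pass
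with gate $f$ and a backward pass. The last three runners then give
$c'(f(s))c'(s')^{-1}=1$, so $s'=f(s)$.

Hence the strings read off from the routing form an orbit of $\Phi$, as
long as the run. Since $\{0,1\}^N$ is finite, $\Phi$ has a periodic point.
\end{proof}

\begin{theorem}\label{thm:hard}
There is $\epsilon>0$ such that the following hold for each fixed
$n\ge n_0$.
\begin{enumerate}
\item[(i)] It is PSPACE-complete to decide, given a word for $g\in B_n$ and
an integer $\theta$, whether $t(g)\le\theta$.
\item[(ii)] For infinitely many $g\in B_n$, the denominator of $t(g)$
exceeds $2^{|g|^\epsilon}$. For these braids, no power $g^k$ with
$1\le k\le2^{|g|^\epsilon}$ is conjugate to a periodically geodesic braid.
\end{enumerate}
\end{theorem}

\begin{proof}
Adding trivial strands does not change lengths, because they can be deleted
from any diagram. So we may take $n=n_0$.

(i)\ \ The problem is in PSPACE by Theorem~\ref{thm:pspace}. By
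Proposition~\ref{prop:red}, $t(\hat g)\le\theta$ if and only if $\Phi$ has
a periodic point. It remains to see that this condition is PSPACE-hard.

Given a polynomial-space machine and an input, let $\Phi$ act on a
configuration together with a binary clock. The maximal value of the clock
is chosen to exceed the running time. Below this value, $\Phi$ advances the
clock and the machine, and leaves halting configurations unchanged. At the
maximal value, $\Phi$ is defined only if the configuration is accepting,
and it then resets the clock and restores the initial configuration. Every
long orbit passes through a reset. So $\Phi$ has a periodic point if and
only if the machine accepts.

(ii)\ \ Let $\Phi$ add $1$ to an $m$-digit binary counter, and be undefined
on overflow. It is given by a program of size polynomial in $m$, on
$N=O(m)$ bits. It has no periodic point, and $\Phi^{2^m-1}$ is defined at
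zero. By Proposition~\ref{prop:red},
$$0<t(\hat g)-\theta\le\frac{CN}{2^m-1}.$$
So the denominator of $t(\hat g)$ is at least $(2^m-1)/CN$, while
$|\hat g|$ is bounded by a polynomial in $m$. Finally, if $\hat g^k$ is
conjugate to a periodically geodesic braid, then $k\,t(\hat g)$ is an
integer, so $k$ is a multiple of this denominator.
\end{proof}

\end{document}
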